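\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\cE{\mathcal E}
\def\cB{\mathcal B}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\cM{\mathcal M}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\bW{\mathbf W}
\def\bla{\boldsymbol\lambda}
\def\te{\tilde e}
\def\tm{\tilde m}
\def\dd{\mathfrak d}
\def\la{\langle}
\def\ra{\rangle}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\eps{\varepsilon}

\title{Asymptotics of distant multi-bubbles for the energy-critical wave equation in dimension $5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study global solutions of the focusing energy-critical wave equation in dimension $5$ which decompose, without radiation, into $K\ge2$ ground states concentrating at mutually distant points. For bubbles of the same sign we prove the conjecture of Jendrej and Martel, with no assumption on the ratios of the scales: each scale is asymptotic to $c_kt^{-2}$, where $(c_k)$ solves an algebraic system. Conversely, every solution of this system is realized, with an error $O(t^{-2})$ which is optimal. For bubbles of different signs the conjecture is false: we construct four bubbles concentrating at the rate $t^{-1}$.
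\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
This article is about the equation
\begin{equation}\label{nlw}
\partial_t^2u=\Delta u+f(u),\qquad f(u)=|u|^{4/3}u,\qquad x\in\R^5 .
\end{equation}
By a solution we mean a function $u\in L^{7/3}_{\rm loc}L^{14/3}$ such that $\vec u=(u,\partial_tu)$ is continuous with values in $\cE=\dot H^1\times L^2$; see \cite{KeM} for the Cauchy theory. The energy
\[
E(\vec u)=\int\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2-F(u),\qquad F(u)=\tfrac3{10}|u|^{10/3},
\]
is conserved. The ground state $W(x)=(1+|x|^2/15)^{-3/2}$ generates the stationary solutions $W_{\lambda,y}=\lambda^{-3/2}W((\cdot-y)/\lambda)$, called bubbles.

Bounded solutions are known to split into solitons and radiation, along a sequence of times in general \cite{DJKM} and for all times in the radial case \cite{DKM}. These theorems leave the parameters of the solitons undetermined. Explicit regimes were constructed, for example, in \cite{Jc,Jw,MM}. Here we consider the following one. Given $K\ge2$ and signs $\iota_k=\pm1$, a solution on $[T,\infty)$ is a \emph{distant multi-bubble} if there are continuous functions $\lambda_k>0$ and $y_k\in\R^5$ such that, as $t\to\infty$,
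\begin{equation}\label{distant}
\Big\|\vec u(t)-\Big(\sum_k\iota_kW_{\lambda_k(t),y_k(t)},0\Big)\Big\|_\cE\to0,\qquad\lambda_k(t)\to0,\qquad|y_j(t)-y_k(t)|\simeq1\quad(j\ne k).
\end{equation}
It is \emph{positive} if all $\iota_k=1$. For distinct points $z_k$, the relevant algebraic system is
\begin{equation}\label{alg}
6c_k=\kappa\,c_k^{1/2}\sum_{j\ne k}\iota_j\iota_k\frac{c_j^{3/2}}{|z_j-z_k|^3},\qquad c_k>0,\qquad\kappa=\frac{128\sqrt{15}}{7\pi},
\end{equation}
and we set $\dd(t)=\|\vec u(t)-(\sum_k\iota_kW_{c_kt^{-2},z_k},0)\|_\cE$.

For arbitrary distinct points, Jendrej and Martel \cite{JM} constructed a positive multi-bubble with $\dd(t)\ls t^{-1/3}$, for a solution $c$ of \eqref{alg} obtained by a global minimization. They conjectured that distant multi-bubbles cannot concentrate at any other rate. The best result in this direction is due to Jendrej, Zhang and Zhao \cite{JZZ}. They consider positive multi-bubbles with convergent centers and \emph{assume that the ratios $\lambda_j/\lambda_k$ are bounded}. They prove that $\lambda_k\simeq t^{-2}$ and that $(t^2\lambda_k)_k$ approaches a connected component of the set of solutions of \eqref{alg}. They also show that this set can contain a curve, and conjecture that some solutions drift along it forever. A construction in dimension $4$ is given in \cite{GJZ}.

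Our first theorem removes the assumption on the scales and shows that there is no drift.

\begin{theorem}\label{th1}
Let $u$ be a positive distant multi-bubble. There exist distinct points $z_k$ and a solution $c$ of \eqref{alg} such that
\[
t^2\lambda_k(t)\to c_k,\qquad t^2|y_k(t)-z_k|\to0,\qquad\dd(t)\to0 .
\]
Moreover, $\liminf_{t\to\infty}t^2\dd(t)>0$.
\end{theorem}

The second theorem is the converse. No minimality or non-degeneracy of $c$ is needed.

\begin{theorem}\label{th2}
Let $z_k$ be distinct points, $\iota_k$ any signs, $c$ any solution of \eqref{alg}, and $0<\gamma<2$. There is a solution of \eqref{nlw} on some interval $[T_0,\infty)$ with $\dd(t)\ls t^{-\gamma}$. If all the signs are equal, one can take $\gamma=2$.
\end{theorem}

Thus the asymptotic behaviors of positive distant multi-bubbles are exactly those given by \eqref{alg}, and the best possible error is $t^{-2}$. The third theorem shows that positivity cannot be omitted from Theorem~\ref{th1}.

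\begin{theorem}\label{th3}
Let $d_1,d_2>0$ satisfy $d_1^{-3}=d_2^{-3}+(d_1^2+d_2^2)^{-3/2}$. Let $z_1,\dots,z_4$ be the points $(\pm d_1,\pm d_2,0,0,0)$, and let $\iota_k$ be the sign of the second coordinate of $z_k$. There exist $c>0$ and $\xi_k\in\R^5$ such that, for any $0<\gamma<\frac12$, some solution of \eqref{nlw} on an interval $[T_0,\infty)$ satisfies
\[
\Big\|\vec u(t)-\Big(\sum_{k=1}^4\iota_kW_{c/t,\;z_k+\xi_k/t},0\Big)\Big\|_\cE\ls t^{-\gamma}.
\]
\end{theorem}

In this configuration the leading interactions cancel, and the rate is set by the motion of the centers. This mechanism was discovered by Kim and Merle \cite{KiM} for the critical heat equation in dimensions $N\ge7$. We do not classify sign-changing multi-bubbles, and we do not study uniqueness.

\subsection{Notation}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^5)$, $\la\cdot,\cdot\ra$ for the $L^2$ product and $\la x\ra=(1+|x|^2)^{1/2}$. The letters $c_0$ and $C$ denote small and large positive constants, and $\simeq$ means $\ls$ and $\gs$. Set
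\[
\Lambda=\tfrac32+x\cdot\nabla,\qquad m=\|\Lambda W\|_2^2,\qquad\tm=\|\partial_1W\|_2^2,\qquad\kappa_0=15^{3/2}\!\int W^{7/3}=\tfrac23m\kappa .
\]
The operator $-\Delta-f'(W)$ annihilates $\Lambda W$ and $\nabla W$. Its negative eigenvalue is $-\nu^2$, with a radial, exponentially decaying eigenfunction $Y$, $\|Y\|_2=1$.

Given scales $\bla=(\lambda_k)$ and centers $y=(y_k)$, let
\[
W_k=\iota_kW_{\lambda_k,y_k},\quad\bW=\sum_kW_k,\quad\Lambda_k=\tfrac32+(x-y_k)\cdot\nabla,\quad\lambda=\max_k\lambda_k,\quad J=\sum_{j\ne k}(\lambda_j\lambda_k)^{3/2}.
\]
The functions $\Phi_k$, $Y_k$, $Z_k$ are $\iota_k\lambda_k^{-5/2}\phi((\cdot-y_k)/\lambda_k)$ with $\phi=\Lambda W$, $Y$, $\Delta\Lambda W$ respectively. Thus $\partial_tW_k=-\lambda_k'\Phi_k-y_k'\cdot\nabla W_k$. We always have $4d\le|y_j-y_k|\ls1$ for a fixed $d>0$. Let $B_k=B(y_k,d)$, and let $\chi_k=\chi(\cdot-y_k)$, where $0\le\chi\le1$ is smooth, radial, supported in $B(0,d)$ and equal to $1$ on $B(0,d/2)$.

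\subsection{Finite dimensional dynamics}
The formal equations for the parameters are $m\lambda_k''=\partial_{\lambda_k}U$ and $\tm y_k''=\nabla_{y_k}U$, where
\[
U(\bla,y)=\kappa_0\sum_{j<k}\iota_j\iota_k(\lambda_j\lambda_k)^{3/2}|y_j-y_k|^{-3}.
\]
We shall derive them for corrected scales $\zeta_k$ and velocities $\beta_k$, $\pi_k$, in the form
\begin{equation}\label{ode}
\begin{aligned}
|\zeta_k'+\beta_k|+|y_k'-\pi_k|&\ls t^{-\sigma-1-q},\\
|m\beta_k'+\partial_{\lambda_k}U(\zeta,y)|+|\tm\pi_k'-\nabla_{y_k}U(\zeta,y)|&\ls t^{-\sigma-2-q}.
\end{aligned}
\end{equation}
We look for regimes $\zeta_k\approx c_kt^{-\sigma}$, $y_k\approx z_k+\xi_kt^{-\sigma}$, and measure the deviation by
\[
X=\big(t^\sigma\zeta-c,\ t^{\sigma+1}\beta-\sigma c,\ t^\sigma(y-z)-\xi,\ t^{\sigma+1}\pi+\sigma\xi\big).
\]
For Theorem~\ref{th2} we take $\sigma=q=2$ and $\xi=0$. For Theorem~\ref{th3} we take $\sigma=1$, $q=\frac12$, and work with functions odd in $x_2$ and even in the other variables; the parameters then inherit these symmetries.

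\begin{lemma}\label{le:ode}
In both cases (with suitable $c$, $\xi$ in the second), \eqref{ode} and $X=o(1)$ imply
\[
tX'=\mathbf MX+O(|X|^2+t^{-q})
\]
for a constant matrix $\mathbf M$. If $\sigma=2$ and the signs are equal, the eigenvalues of $\mathbf M$ have real parts at least $-1$.
\end{lemma}
\begin{proof}
Let $\sigma=2$. Then $t^4\nabla_yU=O(t^{-2})$ and $t^4\nabla_{\bla}U(\zeta,y)=\nabla_{\bla}U(t^2\zeta,z)+O(t^{-2})$, while \eqref{alg} reads $\nabla_{\bla}U(c,z)=6mc$. Taylor's formula gives the system. The eigenvalues of $\mathbf M$ are $2$, $3$ and the roots $\theta$ of $(\theta-2)(\theta-3)=\eta$, where $\eta$ is an eigenvalue of $m^{-1}\nabla^2_{\bla}U(c,z)$. For equal signs this symmetric matrix has nonnegative entries, and by homogeneity it has the positive eigenvector $c$ with eigenvalue $12$. Hence $\eta\le12$ by the Perron--Frobenius theorem, and $\operatorname{Re}\theta\ge-1$.

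Let $\sigma=1$ and $z_1=(d_1,d_2,0,0,0)$. All the parameters are determined by $\zeta_1$ and $y_1=(y^1,y^2,0,0,0)$, and
\[
\partial_{\lambda_1}U=\tfrac{3\kappa_0}{16}\zeta_1^2\varphi(y_1),\qquad\nabla_{y_1}U=\tfrac{\kappa_0}{16}\zeta_1^3\nabla\varphi(y_1),\qquad\varphi(y_1)=(y^1)^{-3}-(y^2)^{-3}-|y_1|^{-3}.
\]
We have $\varphi(z_1)=0$ and $\nabla\varphi(z_1)\ne0$. Therefore $t\varphi(y_1)=\nabla\varphi(z_1)\cdot t(y_1-z_1)+O(t^{-1})$. The constant terms in the equation of $X$ vanish if
\[
2mc=\tfrac{3\kappa_0}{16}c^2\,\nabla\varphi(z_1)\cdot\xi_1,\qquad2\tm\xi_1=\tfrac{\kappa_0}{16}c^3\nabla\varphi(z_1).
\]
These equations are solved by $c^4=1024\,m\tm/(3\kappa_0^2|\nabla\varphi(z_1)|^2)$.
\end{proof}

The main difficulty in Theorem~\ref{th1} is to exclude a bubble much smaller than the others. Formally it obeys $\lambda_k''\simeq t^{-3}\lambda_k^{1/2}$ and collapses in finite time. However, $\lambda_k=0$ also solves this equation, and the errors due to the large bubbles are only polynomially small, whereas $\lambda_k$ has no a priori lower bound. We therefore split $u=v+w$. The background $v$ contains the large bubbles and is regular enough to be \emph{pointwise positive} near the small ones. The remainder in $w$ is controlled by the small scales alone. A virial inequality for $w$ then forces the collapse.

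Virial corrections of modulation parameters go back to \cite{RS}, and are used for wave equations in \cite{Jw,JL,JM,JZZ}. Our correction of the scale is a variant of those in \cite{JL,JZZ}. Energy estimates relative to a regular background, assumed there to be given, appear in \cite{Jb,Jc}.

Section~\ref{s2} contains the estimates common to all the proofs. Theorem~\ref{th1} is proved in Section~\ref{s3}, and Theorems~\ref{th2} and~\ref{th3} in Section~\ref{s4}. The quoted results are stated in the Appendix.

\section{Modulation and virial estimates}\label{s2}
In this section $K\ge1$, the signs are arbitrary and $\lambda$ is small. The constants do not depend on the ratios $\lambda_j/\lambda_k$.

\subsection{Interactions}
Let $G=f(\bW)-\sum_kf(W_k)$ and $\widehat W_k=\bW-W_k$.

\begin{lemma}\label{le:int}
For $j\ne k$,
\begin{gather}
\int(|W_j|+|\nabla W_j|)(|W_k|+|\nabla W_k|)\ls(\lambda_j\lambda_k)^{3/2},\label{overlap}\\
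\big\||W_j|^{4/3}W_k\big\|_{10/7}+\|G\|_{10/7}+\big\||x-y_k|G\big\|_{L^2(B_k)}\ls J,\label{Gbound}\\
\la\Lambda_kW_k,G\ra=-\lambda_k\partial_{\lambda_k}U+O(\lambda^{3/2}J),\qquad\la\chi_k\nabla\bW,G\ra=-\nabla_{y_k}U+O(\lambda^4),\label{force}\\
E(\bW,0)=KE(W,0)-U+O(\lambda^{3/2}J).\label{EW}
\end{gather}
\end{lemma}
\begin{proof}
We have $|W_k|\simeq\lambda_k^{3/2}(\lambda_k+|x-y_k|)^{-3}$, each derivative gains a factor $(\lambda_k+|x-y_k|)^{-1}$, and $|G|\ls\sum_{i\ne j}|W_i|^{4/3}|W_j|$. Integrating separately over the balls $B_i$ and their complement gives \eqref{overlap} and \eqref{Gbound}.

For \eqref{force}, the exterior of $B_k$ contributes $O(\lambda^{3/2}J)$ by \eqref{Gbound}. In $B_k$, for any $\theta\in[\frac13,1]$,
\[
G=f'(W_k)\widehat W_k+O\big(|W_k|^\theta|\widehat W_k|^{7/3-\theta}+J\big).
\]
Tested against $\Lambda_kW_k$ with $\theta=\frac56$, the remainder is $O(\lambda^{3/2}J)$. Tested against $\nabla W_k$ with $\theta=\frac23$, it is $O(\lambda^4)$. Also $\la\chi_k\nabla\widehat W_k,G\ra=O(\lambda^{3/2}J)$. In the main terms we expand $\widehat W_k$ at $y_k$, and use $\la\Lambda W,f'(W)\ra=-\frac32\int W^{7/3}$ and $f'(W_k)\nabla W_k=\nabla f(W_k)$. In the first formula the linear Taylor term drops out by parity, and the quadratic one is $O(\lambda^2|\log\lambda|J)$. This proves \eqref{force}.

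Finally, replace $\bla$ by $s\bla$, $0<s\le1$. Then $\partial_sE(\bW,0)=s^{-1}\sum_k\la\Lambda_kW_k,G\ra$, and \eqref{EW} follows from \eqref{force} by integration.
\end{proof}

\subsection{Modulation}
Let $\vec w\in C(I;\cE)$, $w\in L^{7/3}_{\rm loc}L^{14/3}$, solve the forced equation
\begin{equation}\label{forced}
\partial_t^2w=\Delta w+f(w)+H,\qquad H\in L^1_{\rm loc}L^2,
\end{equation}
and stay close to a sum of $K$ bubbles with small scales. By the implicit function theorem in the variables $(\log\lambda_k,y_k/\lambda_k)$, we can adjust the parameters so that they are $C^1$ and
\begin{equation}\label{ortho}
\vec w=(\bW+g,\dot g),\qquad\la Z_k,g\ra=0,\qquad\la\nabla W_k,g\ra=0.
\end{equation}
In these variables the adjustment is bounded by the initial distance to the bubbles. Define
\begin{gather*}
b_k=m^{-1}\la\Phi_k,\dot g\ra,\qquad\psi_k=b_k\Phi_k-y_k'\cdot\nabla W_k,\qquad n=\dot g-\sum_k\psi_k,\\
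e=\|(g,\dot g)\|_\cE,\qquad\te=\|\nabla g\|_2+\|n\|_2,\qquad a_k^\pm=\la Y_k,\dot g\ra\pm\nu\lambda_k^{-1}\la Y_k,g\ra,\\
|a|^2=\sum_k\big((a_k^+)^2+(a_k^-)^2\big),\qquad R_0=e^3+\lambda e^2+(\lambda^{3/2}+e)J.
\end{gather*}
The remainder satisfies
\begin{equation}\label{geq}
\begin{aligned}
\partial_tg&=\dot g-\partial_t\bW=n+\sum_j(\lambda_j'+b_j)\Phi_j,\\
\partial_t\dot g&=\Delta g+f(W_k+g)-f(W_k)+\Gamma_k+G+H,
\end{aligned}
\end{equation}
where $|\Gamma_k|\ls|g||\widehat W_k|(|W_k|+|\widehat W_k|+|g|)^{1/3}$. Distinguishing the regions where $|g|$ is smaller or larger than $|W_k|+|\widehat W_k|$, we get from \eqref{Gbound}
\begin{equation}\label{Gamma}
\int|W_k\Gamma_k|\ls eJ+e^{10/3},\qquad\big\||x-y_k|\Gamma_k\big\|_{L^2(B_k)}\ls\lambda^{3/2}e.
\end{equation}
All the integrations by parts below are justified by mollifying \eqref{geq} in $x$, since its source terms are in $L^1_{\rm loc}\cE$.

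\begin{lemma}\label{le:mod}
We have $|\lambda_k'|+|y_k'|+\te\ls e$ and
\begin{gather}
|\tm y_k'+\la\nabla W_k,\dot g\ra|\ls e^2+\lambda^2e,\qquad|\lambda_k'+b_k|\ls|\la Z_k,\dot g-\psi_k\ra|+e^2+\lambda e\ls\te+e^2+\lambda e,\label{mod}\\
\lambda_k(a_k^\pm)'=\pm\nu a_k^\pm+O\Big(e^2+\lambda e+J+\int|W_kH|\Big),\label{aeq}\\
c_0\te^2-C(|a|^2+R_0)\le E(\vec w)-KE(W,0)+U-\tfrac12\sum_k(mb_k^2+\tm|y_k'|^2)\le C(\te^2+R_0).\label{energy}
\end{gather}
In particular,
\begin{equation}\label{energy0}
e^2\ls|E(\vec w)-KE(W,0)|+J+|a|^2,
\end{equation}
and $A=\sum_k\lambda_k((a_k^+)^2-(a_k^-)^2)$ satisfies
\begin{equation}\label{Aeq}
|A|\ls\lambda e^2,\qquad A'=2\nu|a|^2+O\Big(R_0+e\sum_k\int|W_kH|\Big).
\end{equation}
\end{lemma}
\begin{proof}
Differentiate \eqref{ortho}. Derivatives of the test functions give $O((|\lambda_k'|+|y_k'|)e)$. By \eqref{overlap}, products of $Z_k$ or $\Phi_k$ with $\Phi_j$ or $\nabla W_j$, $j\neq k$, are $O(\lambda)$; with $\nabla W_k$ in place of $Z_k$ they are $O(\lambda^2)$. Since $\la Z_k,\Phi_k\ra=-\|\nabla\Lambda W\|_2^2$, we obtain the first bound and \eqref{mod}. For \eqref{aeq}, use \eqref{geq}, \eqref{Gbound}, \eqref{Gamma}, the equation of $Y$, its orthogonality to $\Lambda W$ and $\nabla W$, and $\lambda_k|Y_k|\ls|W_k|$. Estimate \eqref{Aeq} follows.

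By the definition of $b_k$ and \eqref{mod},
\begin{equation}\label{northo}
|\la\Phi_k,n\ra|\ls\lambda e,\qquad|\la\nabla W_k,n\ra|\ls e^2+\lambda e,
\end{equation}
so $\|\dot g\|_2^2=\|n\|_2^2+\sum_k(mb_k^2+\tm|y_k'|^2)+O(R_0)$. Moreover,
\[
E(\vec w)=E(\bW,0)+\tfrac12\|\dot g\|_2^2-\la G,g\ra+\tfrac12\int\big(|\nabla g|^2-f'(\bW)g^2\big)+O(e^3).
\]
Lemma~\ref{le:int} and the coercivity (A1) of the Appendix yield \eqref{energy} and \eqref{energy0}.
\end{proof}

\subsection{A virial identity}
We use a multiplier of Morawetz type \cite{Mo}, for which the errors are powers of the truncation radius $\rho$ and of $\lambda/\rho$. Fix $k$ and $\rho\in(0,1]$, and take the origin at $y_k$. Set
\[
\varsigma=\la x/\rho\ra,\qquad\mathsf c=2\varsigma^{-1}-\tfrac12\varsigma^{-3},\qquad\cX=\chi_k\big(\varsigma^{-1}x\cdot\nabla+\mathsf c\big),\qquad P_k=\la\Lambda_kW_k+\cX g,\dot g\ra.
\]

\begin{lemma}\label{le:vir}
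Let $\eps=\min(1,\lambda/\rho)$ and $R_1=\rho\te^2+\eps e^2+R_0+\rho e\|H\|_{L^2(B_k)}$. With constants independent of $\rho$, we have $|P_k-m\lambda_kb_k|\ls\rho e\te$ and
\begin{equation}\label{vir}
-P_k'=mb_k^2+Q_k+\lambda_k\partial_{\lambda_k}U-\la\Lambda_kW_k,H\ra+O\big(\eps^{1/2}(|b_k|+|\lambda_k'|)\te+R_1\big),
\end{equation}
where $0\le Q_k\ls\te^2+\lambda e^2$. Furthermore,
\begin{equation}\label{vir0}
-P_k'\ge c_0\big(b_k^2+(\lambda_k')^2\big)+\lambda_k\partial_{\lambda_k}U-\la\Lambda_kW_k,H\ra-CR_1 .
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from Hardy's inequality and
\begin{equation}\label{Xg}
|\cX g|\ls\min(|x|,\rho)\big(|\nabla g|+|g|/|x|\big)\mathbf 1_{B_k}.
\end{equation}
Direct computation gives
\[
\tfrac12\operatorname{div}(x/\varsigma)-\mathsf c=\varsigma^{-3},\qquad\nabla(x/\varsigma)\ge\varsigma^{-3}\mathrm{Id},\qquad\rho^2\Delta\mathsf c=-4\varsigma^{-3}-6\varsigma^{-5}+\tfrac{15}2\varsigma^{-7}<0.
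\]
On the support of $\nabla\chi_k$, the functions $x/\varsigma$, $\mathsf c$, $\nabla\mathsf c$ are $O(\rho)$, and $\dot g$ has $L^2$ norm $O(\te+\lambda^{1/2}e)$. Integrating by parts, with $\Psi=\chi_k\varsigma^{-3}$, we find
\begin{equation}\label{ibp}
\la\cX\dot g,\dot g\ra=-\int\Psi\dot g^2+O(R_1),\qquad\la\cX g,\Delta g\ra=-\widetilde Q+O(R_1),\qquad0\le\widetilde Q\ls\te^2.
\end{equation}
Let $\theta=\min(1,|x|^2/\rho^2)$. The functions $1-\Psi$, $1-\chi_k/\varsigma$, $\frac32-\chi_k\mathsf c$ and $5-\operatorname{div}(\chi_kx/\varsigma)$ are $O(\theta)$. By scaling,
\[
\int\theta\frac{W_k^2}{\lambda_k^2}+\Big\|\frac{\theta W_k}{\lambda_k+|x|}\Big\|_2+\|\theta Z_k\|_2+\big\|\theta|x|^2|W_k|^{4/3}\big\|_\infty\ls\eps .
\]
With \eqref{overlap}, this gives $\int\theta\lambda_k^{-1}|W_k|(|\dot g|+|\psi_k|)\ls\eps^{1/2}\te+\eps e$. Below, $\approx$ means equality up to the error in \eqref{vir}.

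\emph{Terms not involving $\partial_t\dot g$.} Differentiating the coefficients of $\cX$ gives $O(e^3)$. The other terms are
\[
-y_k'\cdot\la\nabla W_k,\dot g\ra+\la\cX\dot g,\dot g\ra+\la(\Lambda_k-\cX)\partial_tW_k,\dot g\ra-\la\cX\partial_t\widehat W_k,\dot g\ra.
\]
The first is $\approx\tm|y_k'|^2$ by \eqref{mod}. The third is $\approx0$, because
\[
|(\Lambda_k-\cX)\partial_tW_k|\ls\theta|W_k|\big(|\lambda_k'|/\lambda_k+e/(\lambda_k+|x|)\big).
\]
The fourth is $O(\rho\lambda^{1/2}e\te+\lambda e^2)$, since $|\cX\partial_t\widehat W_k|\ls\lambda^{1/2}e\min(1,\rho/|x|)$ and $\|\psi_j\|_{L^1(B_k)}\ls\lambda^{1/2}e$ for all $j$. For the second, \eqref{mod} and the bounds involving $\theta$ give
\[
\int\Psi\psi_k^2\approx mb_k^2+\tm|y_k'|^2,\qquad\int\Psi\psi_k(\dot g-\psi_k)\approx\la\psi_k,\dot g-\psi_k\ra\approx0 .
\]
By \eqref{ibp}, the four terms sum to $\approx-mb_k^2-\int\Psi(\dot g-\psi_k)^2$.

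\emph{Terms involving $\partial_t\dot g$.} By \eqref{Xg}, \eqref{Gamma} and Lemma~\ref{le:int},
\[
\la\Lambda_kW_k+\cX g,\Gamma_k+G+H\ra\approx-\lambda_k\partial_{\lambda_k}U+\la\Lambda_kW_k,H\ra.
\]
Put $N_1=f(W_k+g)-f(W_k)$ and $N_2=N_1-f'(W_k)g$. Then $\la\Lambda_kW_k,\Delta g+N_1\ra=\la\Lambda_kW_k,N_2\ra$. Let
\[
\mathcal A=\chi_k\varsigma^{-1}x\cdot\nabla+\tfrac3{10}\operatorname{div}(\chi_kx/\varsigma).
\]
The function $N_3=F(W_k+g)-F(W_k)-f(W_k)g$ satisfies $\nabla N_3=N_1\nabla g+N_2\nabla W_k$ and $\frac{10}3N_3=N_1g+N_2W_k$. Hence $\la\mathcal Ag,N_1\ra=-\la\mathcal AW_k,N_2\ra$. Since $\cX-\mathcal A$ is a multiplication by $O(\theta)$ and $|(\Lambda_k-\mathcal A)W_k|\ls\theta|W_k|$,
\[
|\la\Lambda_kW_k,N_2\ra+\la\cX g,N_1\ra|\ls\int\theta|W_k|^{4/3}g^2+\int|g|^{10/3}\ls\eps e^2+e^3.
\]
This proves \eqref{vir} with $Q_k=\widetilde Q+\int\Psi(\dot g-\psi_k)^2$. Finally, \eqref{mod} gives $(\lambda_k'+b_k)^2\ls Q_k+\eps e^2+e^3$, and \eqref{vir0} follows by Young's inequality.
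\end{proof}

\subsection{The reduced system}
Let $H=0$. Let either $\sigma=2$ and $6<p\le8$, or $\sigma=1$ and $p=\frac92$. Put $q=p-2\sigma-2\in(0,\sigma]$. For a set of indices $\cB$, let $U_\cB$ be the potential of the corresponding bubbles. For $k\in\cB$, define
\[
\zeta_k=\lambda_k-m^{-1}\la\chi_k\Phi_k,g\ra,\qquad\beta_k=\frac{P_k}{m\zeta_k},\qquad\pi_k=-\tm^{-1}\int\chi_k\nabla w\,\partial_tw .
\]

\begin{proposition}\label{pr:red}
Assume that on $[t_1,t_2]$, with $t_1$ large and $t_2\le\infty$,
\begin{gather}
\lambda\ls t^{-\sigma},\quad e\ls t^{-\sigma-1},\quad|\nabla U_\cB(\bla,y)|\ls t^{-\sigma-2},\quad\lambda_k\gs t^{-\sigma},\quad b_k\gs t^{-\sigma-1}\quad(k\in\cB),\label{rough}\\
|a|^2+\lambda^{3/2}\sum_{k\notin\cB}\lambda_k^{3/2}\ls t^{-p}.\label{rough2}
\end{gather}
If $t_2<\infty$, assume also that $\cB$ contains all the indices and that $\te(t_2)^2\ls t_2^{-p}$. If $t_2=\infty$, assume that $E(\vec w)=KE(W,0)$. Fix $\rho$ small, depending on the constants in \eqref{rough}. Then
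\[
\te^2+\sum_{k\notin\cB}(b_k^2+|y_k'|^2)\ls t^{-p}.
\]
Moreover, for $k\in\cB$, we have $|\zeta_k-\lambda_k|+|\beta_k-b_k|\ls t^{-\sigma-1-q}$, and \eqref{ode} holds with $U_\cB$ in place of $U$.
\end{proposition}
\begin{proof}
Set $\omega=t^{-\sigma/2}\te+t^{-2\sigma-1}$ and $\cR=\rho\te^2+\rho^{-2}t^{-p}$. By Young's inequality, $t^{-\sigma-1}\omega$ and the error in \eqref{vir} are $O(\cR)$. Let $k\in\cB$. We have
\[
\|\chi_k\Phi_k\|_{10/7}+\|\partial_t(\chi_k\Phi_k)\|_{10/7}+\|(1-\chi_k)\Phi_k\|_2\ls\lambda^{1/2}.
\]
So \eqref{geq} and \eqref{northo} give $\frac d{dt}\la\chi_k\Phi_k,g\ra=m(\lambda_k'+b_k)+O(\omega)$, and
\begin{equation}\label{close}
|\zeta_k-\lambda_k|+|\beta_k-b_k|+|\zeta_k'+\beta_k|\ls\omega .
\end{equation}
In $m\beta_k'=(P_k'-m\beta_k\zeta_k')/\zeta_k$ the terms $mb_k^2$ cancel. Since $|\nabla U_\cB(\zeta,y)-\nabla U_\cB(\bla,y)|\ls t^{-\sigma}\omega$, we obtain
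\begin{equation}\label{beta}
m\beta_k'=-\partial_{\lambda_k}U_\cB(\zeta,y)-Q_k/\zeta_k+O(t^\sigma\cR).
\end{equation}
Next, by the local conservation of momentum, $\tm\pi_k'$ is an integral over the support of $\nabla\chi_k$. Up to terms containing $\partial_tw$, it equals $-\la\chi_k\nabla w,\Delta w+f(w)\ra$, written in divergence form. On this support we replace $w$ by $\bW$. Then \eqref{force} and \eqref{mod} give
\begin{equation}\label{mom}
\tm\pi_k'=\nabla_{y_k}U(\bla,y)+O(\lambda^4+\lambda^{3/2}\te+\te^2+\lambda e^2),\qquad|\pi_k-y_k'|\ls\lambda^{3/2}e+e^2.
\end{equation}
In particular, $\tm\pi_k'=\nabla_{y_k}U_\cB(\zeta,y)+O(t^\sigma\cR)$ and $|\pi_k-y_k'|\ls\omega$.

Consider
\[
\cH=E(\vec w)-KE(W,0)+U_\cB(\zeta,y)-\tfrac12\sum_{k\in\cB}(m\beta_k^2+\tm|\pi_k|^2).
\]
By \eqref{energy} and \eqref{close}, for $\rho$ small,
\[
\cH\ge c_0\te^2+c_0\sum_{k\notin\cB}(b_k^2+|y_k'|^2)-C_\rho t^{-p}.
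\]
Since $\beta_k>0$ and $Q_k\ge0$, the equations above give
\[
\cH'=\sum_{k\in\cB}\beta_kQ_k/\zeta_k+O(\cR/t)\ge-C\cR/t.
\]
If $C\rho\le c_0$, it follows that $(t\cH)'\ge-C_\rho t^{-p}$. Now $\cH(t_2)\ls t_2^{-p}$ if $t_2<\infty$, and $t\cH\to0$ if $t_2=\infty$. Hence $\cH\ls t^{-p}$, which is the first conclusion. It implies $\omega\ls t^{-\sigma-1-q}$ and $Q_k+\cR\ls t^{-p}$, and the other conclusions follow.
\end{proof}

\section{Rigidity of positive multi-bubbles}\label{s3}
Let $u$ be a positive distant multi-bubble. We apply Section~\ref{s2} with $w=u$ and $H=0$, for large $t$. We have $U\simeq J$, and $E(\vec u)=KE(W,0)$ by \eqref{EW}. Hence $e^2\ls J+|a|^2$.

\subsection{The two largest scales}
\begin{lemma}\label{le:two}
The two largest scales are $\simeq t^{-2}$. Moreover, $e\ls t^{-3}$ and $|a|\ls t^{-4}$.
\end{lemma}
\begin{proof}
We first prove $|a|\ls\lambda^2$. Let $M_\pm=\max_k|a_k^\pm|$ and $M=\max(M_+,M_-,\lambda^2)$. The error in \eqref{aeq} is $o(M)$, and $(\log\lambda)'=o(1/\lambda)$. Thus, almost everywhere,
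\[
\pm(\log M_\pm)'\ge\frac\nu{2\lambda}\qquad\text{whenever }M_\pm\ge M/2 .
\]
The ratio $M_+/\max(M_-,\lambda^2)$ therefore increases whenever it is close to $1$. If it were ever at least $1$, it would remain so, and $M_+$ would increase forever. As $M_+\to0$, we get $M=\max(M_-,\lambda^2)$. Next, $M_-/\lambda^2$ decreases whenever it exceeds $\frac12$. So either $M_-\le\lambda^2$ eventually, or $M_-\ge\lambda^2$ for all large $t$. In the second case $e\ls M_-^{3/4}$, and
\[
|(\log\lambda)'|\ls M_-^{3/4}/\lambda\ls-(M_-^{3/4})'
\]
is integrable, contradicting $\lambda\to0$. Hence $|a|\ls\lambda^2$ and $e\ls\lambda^{3/2}$.

Let $\mu$ be the second largest scale, $D=e^2+J$ and $I(t)=\int_t^\infty D$. Fix $\rho$ small. For any index $i$ we have $\sum_{k\ne i}\lambda_k\partial_{\lambda_k}U\ge\frac32U$. So \eqref{vir0} and \eqref{Aeq} give
\[
-\Big(\sum_{k\ne i}P_k-A\Big)'\gs D.
\]
We integrate over $[t,\infty)$, choosing for $i$ the largest bubble at time $t$. Since $\mu\ls D^{2/3}/\lambda$,
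\begin{equation}\label{Imu}
I\ls\mu e+e^2\ls D^{7/6}/\lambda+D .
\end{equation}
Fix $t$ and let $L=\lambda(t)$. Until $\lambda$ reaches $L/2$, \eqref{Imu} gives $D\gs\min((LI)^{6/7},I)$, so that
\[
|\lambda'|\ls D^{1/2}=-I'D^{-1/2}\ls-I'\big((LI)^{-3/7}+I^{-1/2}\big).
\]
Integration yields $L\ls L^{-3/7}I(t)^{4/7}+I(t)^{1/2}$, that is, $I\gs\lambda^{5/2}$. On the other hand, $I\ls\mu\lambda^{3/2}+\lambda^3$ by \eqref{Imu}. Thus $\mu\simeq\lambda$, $I\simeq\lambda^{5/2}$ and $-I'\simeq\lambda^3\simeq I^{6/5}$. It follows that $I\simeq t^{-5}$ and $\lambda\simeq t^{-2}$.
\end{proof}

In particular, the centers converge to distinct points $z_k$, and $|y_k-z_k|\ls t^{-2}$.

\subsection{Large and small bubbles}
\begin{lemma}\label{le:dich}
The indices split into two sets $\cB$ and $\cS$, with $|\cB|\ge2$, such that $\te\ls t^{-11/3}$ and
\begin{align*}
k\in\cB:&\qquad\lambda_k\simeq t^{-2},\quad b_k\simeq\beta_k\simeq t^{-3},\quad|\beta_k'|\ls t^{-4},\quad|\lambda_k'+\beta_k|+|\lambda_k'+b_k|+|y_k'|\ls t^{-11/3};\\
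k\in\cS:&\qquad\lambda_k\ls t^{-26/9},\quad|b_k|+|y_k'|\ls t^{-11/3}.
\end{align*}
\end{lemma}
\begin{proof}
Let $D_k=b_k^2+(\lambda_k')^2+t^{-3}\lambda_k^{3/2}$ and $I_k(t)=\int_t^\infty D_k$. By Lemma~\ref{le:two}, $\lambda_k\partial_{\lambda_k}U\gs t^{-3}\lambda_k^{3/2}$ for every $k$. Suppose that $\te^2\ls t^{-6-\vartheta}$ for some $\vartheta\in[0,\frac43]$; this is true for $\vartheta=0$. Integrating \eqref{vir0} over $[t,\infty)$ with the constant $\rho=t^{-1+\vartheta/2}$, we get
\begin{equation}\label{Ik}
c_0I_k\le\lambda_kb_k+Ct^{-6-\vartheta/2}\le Ct^2D_k^{7/6}+Ct^{-6-\vartheta/2}.
\end{equation}
Let $\cB$ be the set of $k$ with $\liminf t^5I_k>0$, and $\cS$ its complement. For $k\in\cB$, \eqref{Ik} gives $\lambda_kb_k\gs t^{-5}$. Hence $\lambda_k\simeq t^{-2}$ and $b_k\simeq t^{-3}$.

Let $k\in\cS$. By \eqref{Ik}, $(I_k^{1/7})'\le-c_0t^{-12/7}$ as long as $I_k\ge C't^{-6-\vartheta/2}$, with $C'$ large. If $t_0$ is large and $t_0^5I_k(t_0)$ is small, this cannot last throughout $[t_0,2t_0]$. Thus $I_k(2t_0)\le C't_0^{-6-\vartheta/2}$, and by iteration $I_k\ls t^{-6-\vartheta/2}$. Consequently,
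\[
\lambda_k^{7/4}\ls\int_t^\infty\lambda_k^{3/4}|\lambda_k'|\ls\int_t^\infty s^{3/2}D_k\,ds\ls t^{-(9+\vartheta)/2},\qquad t^{-3}\lambda_k^{3/2}\ls t^{-6-(6+3\vartheta)/7}.
\]
In particular $|\cB|\ge2$. Proposition~\ref{pr:red} now allows us to replace $\vartheta$ by $\min(\frac43,\frac{6+3\vartheta}7)$. Starting from $0$, we obtain $\frac67$, $\frac{60}{49}$ and $\frac43$. At the last step $p=\frac{22}3$. The stated bounds follow from Proposition~\ref{pr:red} and \eqref{mod}; for $y_k'$ with $k\in\cB$, integrate the equation of $\pi_k$ from infinity.
\end{proof}

\subsection{A regular background}
In this subsection and the next, we suppose that $\cS\ne\emptyset$. Let $W_\cB$ and $W_\cS$ be the sums of the large and of the small bubbles, and let $\cV=f'(W_\cB)$. Note that
\[
|\partial_tW_\cB|\ls t^{-1}W_\cB,\qquad|\nabla W_\cB|\ls t^2W_\cB.
\]
Let $\cM=\cM(t)$ be the convolution in $x$ with a standard mollifier at scale $\ell=t^{-21/4}$.

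\begin{proposition}\label{pr:v}
For large $t$ there is a solution $v=W_\cB+r$ of
\begin{equation}\label{veq}
\partial_t^2v=\Delta v+f(v)+\cV\cM(u-v),
\end{equation}
with $r\in L^{7/3}L^{14/3}$, such that
\begin{equation}\label{rb}
\|\nabla_{t,x}r\|_2\ls t^{-13/6},\qquad\|\nabla\nabla_{t,x}r\|_2\ls t^{-1/6},\qquad\int^\infty\|\partial_tr\|_{10/3}\,dt<\infty .
\end{equation}
Moreover, $t^3r(t)\to0$ in $L^\infty_{\rm loc}(\R^5\setminus\{z_j:j\in\cB\})$.
\end{proposition}
\begin{proof}
\emph{Step 1. Existence.} Sums in this step are over $j\in\cB$. Write $\partial_tv=\sum\beta_j\Phi_j+\dot r$. Then \eqref{veq} becomes
\[
\partial_tr=\dot r+G_1,\qquad\partial_t\dot r=\Delta r+\cV\cM g+G_2+N(r)+\cV(1-\cM)r,
\]
where $N(r)=f(W_\cB+r)-f(W_\cB)-\cV r$ and
\begin{gather*}
G_1=\sum G_{1,j},\qquad G_{1,j}=(\lambda_j'+\beta_j)\Phi_j+y_j'\cdot\nabla W_j,\\
G_2=f(W_\cB)-\sum f(W_j)+\cV\cM W_\cS-\partial_t\sum\beta_j\Phi_j .
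\end{gather*}
Split $\cV=\sum\cV_j$ proportionally to the functions $W_j^{4/3}$. Then $|\nabla^i\cV_j|\ls t^{4+2i}\la t^2(x-z_j)\ra^{-4}$. For $i=0,1$, Lemma~\ref{le:dich} and the H\"older and Sobolev inequalities give
\[
\big\|\la t^2(x-z_j)\ra\nabla^i(\nabla G_{1,j},\cV_j\cM g)\big\|_2\ls t^{2+2i-11/3},\qquad\|\nabla^iG_2\|_2\ls t^{2i-4}.
\]
Apply (A2) on each interval $[\tau,2\tau]$, with $L=\tau^{-2}$, and sum over dyadic $\tau$. The linear solution $\vec r=(r,\dot r)$ which is generated by these sources and vanishes at $t=\infty$ satisfies
\begin{equation}\label{ball}
\|\nabla^i\vec r\,\|_{S([\tau,\infty))}\le C\tau^{2i-13/6},\qquad i=0,1.
\end{equation}
The remaining terms are perturbative. Indeed,
\begin{gather*}
|N(r)-N(\tilde r)|\ls(W_\cB+|r|+|\tilde r|)^{1/3}(|r|+|\tilde r|)|r-\tilde r|,\\
|\nabla N(r)|\ls(W_\cB+|r|)^{1/3}|r|\,(|\nabla r|+t^2|r|),
\end{gather*}
and $\|W_\cB\|_{L^{7/3}([\tau,2\tau];L^{14/3})}\ls\tau^{9/7}$. So, measured in $L^1L^2$, $N$ gains a factor $\tau^{3/7-13/6}$ at both levels $i=0,1$. Since $\|(1-\cM)h\|_2\ls\ell\|\nabla h\|_2$, the term $\cV(1-\cM)r$ gains $\tau^5\ell=\tau^{-1/4}$. For large times, the Duhamel map therefore preserves the set \eqref{ball} with $2C$ in place of $C$. It is a contraction for the weighted norm with $i=0$, for which this set is complete.

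This gives $r$ and the first two bounds in \eqref{rb}. For the third, $\|G_1\|_{10/3}\ls t^{-5/3}$, and
\[
\int_\tau^{2\tau}\|\dot r\|_{10/3}\,dt\le\int_\tau^{2\tau}\|\dot r\|_2^{3/10}\|\dot r\|_{14/3}^{7/10}\,dt\ls\tau^{-\frac{13}{20}-\frac7{60}+\frac7{10}}=\tau^{-1/15}.
\]

\emph{Step 2. Representation.} Let $\Sigma_R$ be the sphere of center $x$ and radius $R$. The advanced fundamental solution of the wave operator in dimension $5$ acts by
\[
\cK[\phi](t,x)=\frac1{8\pi^2}\int_0^\infty\!\!\int_{\Sigma_R}\Big(\frac\phi{R^3}-\frac{\partial_t\phi}{R^2}\Big)(t+R,\cdot)\,dS\,dR .
\]
We claim that, almost everywhere,
\begin{equation}\label{kirch}
v=\cK[f(W_\cB)+\cV h+N(r)],\qquad h=\cM(u-W_\cB)+(1-\cM)r.
\end{equation}
To see this, apply Duhamel's formula to $\eta(t/T)v$, where $\eta$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. As $T\to\infty$, the extra sources $2T^{-1}\eta'\partial_tv$ and $T^{-2}\eta''v$ tend to $0$ in $L^1L^2$ and $L^1\dot H^1$ respectively. The other terms converge by dominated convergence, because the bounds of Step~3 are bounds on the absolute values of the integrands.

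\emph{Step 3. Pointwise bounds.} Let $x$ range over a bounded set at distance at least $2\delta>0$ from $\{z_j:j\in\cB\}$. Functions on $\Sigma_R$ are evaluated at time $t+R$. Integration along rays and Sobolev's inequality give the trace estimates, uniform in $R$,
\[
\|\phi\|_{L^2(\Sigma_R)}^2\ls\|\phi\|_2\|\nabla\phi\|_2,\qquad\|\phi\|_{L^{8/3}(\Sigma_R)}\ls\|\nabla\phi\|_2,\qquad\|\phi\|_{L^8(\Sigma_R)}\ls\|\nabla^2\phi\|_2 .
\]
By H\"older's inequality, also $\|\phi\|_{L^2(\Sigma_R)}\ls\min(R^{1/2}\|\nabla\phi\|_2,R^{3/2}\|\nabla^2\phi\|_2)$.

\emph{The term $f(W_\cB)$.} For bounded $R$ we have $f(W_\cB)(t+R)=(1+O(t^{-1}))f(W_\cB)(t)$, and $|\partial_tf(W_\cB)|\ls t^{-1}f(W_\cB)$. Large $R$ contribute $O(t^{-7})$. Since $(8\pi^2|x|^3)^{-1}$ is the Green function of $-\Delta$,
\[
\cK[f(W_\cB)](t,x)=W_\cB(t,x)+O(t^{-4}).
\]

\emph{The term $\cV h$.} For $R\le\delta$ we have $\|\cV\|_{L^2(\Sigma_R)}\ls t^{-4}R^2$. For all $R$,
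\[
\|\cV\|_{L^2(\Sigma_R)}\ls\sum_{j\in\cB}\big\la t^2(R-|x-z_j|)\big\ra^{-2},
\]
and the right side has integral $O(t^{-2})$ in $R$. Since $u-W_\cB=W_\cS+g$ and $\|W_\cS\|_2\ls t^{-26/9}$,
\[
\|h\|_{L^2(\Sigma_R)}\ls\min\big(R^{1/2},\ t^{-13/9}\la R\ra^{1/2}\big).
\]
By Lemma~\ref{le:dich}, $\|\partial_t(u-W_\cB)\|_2\ls t^{-11/3}$. The terms $(1-\cM)\partial_tr$ and $(\partial_t\cM)(u-v)$ are $O(\ell)$ in $L^2$ and $O(1)$ in $\dot H^1$. Hence
\[
\|\partial_th\|_{L^2(\Sigma_R)}\ls\ell^{-1/2}t^{-11/3}+\ell^{1/2}\ls t^{-25/24}.
\]
As $|\partial_t\cV|\ls\cV/(t+R)\le\cV/R$, we conclude that $\cK[\cV h]=O(t^{-3-1/24})$.

\emph{The term $N(r)$.} The integrand is bounded by $CR^{-2}(W_\cB+|r|)^{1/3}|r|\,(|\partial_tr|+|r|/R)$. By \eqref{rb}, the last factor is $O(t^{-7/6})$ in $L^2(\Sigma_R)$. Thus
\[
|\cK[N(r)]|\ls t^{-7/6}\int_0^\infty R^{-2}\big\|(W_\cB+|r|)^{1/3}r\big\|_{L^2(\Sigma_R)}\,dR .
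\]
For $R\ge\delta$ the norm is $O(t^{-13/6})$ by the $L^{8/3}$ trace estimate, which contributes $O(t^{-10/3})$. For $R\le\delta$ it is $O(R^{4/3})$ by the $L^8$ trace estimate. So \eqref{kirch} gives $r=O(t^{-7/6})$, locally uniformly away from the points $z_j$, $j\in\cB$. Now if $r=O(t^{-\theta})$ in this sense, with $\theta\le3$, then the region $R\le\delta$ contributes $O(t^{-7/6-4\theta/3})$. Using this with $\theta=\frac76$ and then $\theta=\frac{49}{18}$, we obtain $r=o(t^{-3})$.
\end{proof}

\subsection{Exclusion of the small bubbles}
\begin{proposition}\label{pr:none}
The set $\cS$ is empty.
\end{proposition}
\begin{proof}
The function $w=u-v$ solves \eqref{forced} with
\[
H=f(v+w)-f(v)-f(w)-\cV\cM w,
\]
and $\|\vec w-(W_\cS,0)\|_\cE\ls t^{-13/6}$. We apply Section~\ref{s2} to $w$, with the bubbles indexed by $\cS$. \emph{In this proof, $W_k$, $e$, $b_k$, $a$, $A$, $P_k$ refer to this new decomposition}, and $\mu$ is its largest scale. Thus
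\begin{equation}\label{apriori}
\mu\ls t^{-26/9},\qquad e\ls t^{-13/6},\qquad J\ls\mu^3=o(t^{-3}\mu^{3/2}).
\end{equation}

\emph{Step 1. The forcing term.} On $\Omega=\bigcup_{k\in\cS}B(z_k,2d)$ we have $v=W_\cB+o(t^{-3})\simeq t^{-3}$ and $\cV\ls t^{-4}$. Therefore
\begin{equation}\label{HOm}
|H-f'(w)v|\ls t^{-4}(|w|+|\cM w|)\quad\text{on }\Omega,\qquad\|H\|_{L^2(\Omega)}\ls t^{-3}(\mu^{1/2}+e).
\end{equation}
Outside $\Omega$, we use
\[
|H|\ls(W_\cB+|r|+|w|)^{1/3}(|r|+|w|)|w|+\cV|(1-\cM)w|.
\]
There the $L^{10/7}$ norm of $H$ is $O(t^{-13/3}+\|\cV\|_5\,\ell)=O(t^{-13/4})$. So $\|H\|_{10/7}=o(t^{-3})$, and the exterior of $B(z_k,2d)$ contributes $o(t^{-3}\lambda_k^{3/2})$ to $\int|W_kH|$.

In this ball, $\phi=w-W_k$ is $O(e+\mu^{3/2})$ in $L^{10/3}$, and $|f'(w)-f'(W_k)|\ls W_k^{1/3}|\phi|+|\phi|^{4/3}$. Since $\|W_k\|_2\ls\mu$, \eqref{HOm} and Young's inequality give
\[
\int_{B(z_k,2d)}W_k|H-f'(W_k)v|\ls o(t^{-3}\lambda_k^{3/2})+t^{-3}\mu(e+\mu)\ls o(t^{-3}\mu^{3/2})+e^3.
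\]
Finally,
\[
\int_{B(z_k,2d)}\Lambda_kW_k\,f'(W_k)v=-\Big(\tfrac32\int W^{7/3}+o(1)\Big)\lambda_k^{3/2}W_\cB(t,z_k).
\]
Hence
\begin{equation}\label{sign}
-\sum_{k\in\cS}\la\Lambda_kW_k,H\ra\ge c_0t^{-3}\mu^{3/2}-Ce^3,\qquad\int|W_kH|\ls t^{-3}\mu^{3/2}+e^3.
\end{equation}

\emph{Step 2. Energy.} Let $\chi_0=\sum_{k\in\cS}\chi(\cdot-z_k)$ and
\[
\cG=E(\vec w)-|\cS|E(W,0)-\int(1-\chi_0)\Big(F(v+w)-F(v)-f(v)w-F(w)-\tfrac12\cV w^2\Big).
\]
On the support of $1-\chi_0$, and near it, $w$ is $O(e+\mu^{3/2})$ in $L^{10/3}$ and $\nabla w$ is $O(e+\mu^{3/2})$ in $L^2$. The last integral is thus $o(e^2+\mu^3)$, and $\cG\to0$. With $\cG^*(t)=\sup_{s\ge t}|\cG(s)|$, \eqref{energy0} gives
\begin{equation}\label{eG}
e^2\ls\cG^*+|a|^2+\mu^3.
\end{equation}
Differentiating,
\begin{align*}
\cG'={}&\la\chi_0H+(1-\chi_0)\cV(1-\cM)w,\partial_tw\ra\\
&-\int(1-\chi_0)\Big[\big(f(v+w)-f(v)-f'(v)w\big)\partial_tv-\tfrac12f''(W_\cB)\partial_tW_\cB\,w^2\Big].
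\end{align*}
Since $f''$ is $\frac13$-H\"older, the bracket is bounded by a multiple of
\[
|\partial_tr|(|v|+|w|)^{1/3}w^2+|\partial_tW_\cB|(|r|+|w|)^{1/3}w^2.
\]
Using \eqref{HOm} and $\|\cV\|_\infty\ell\ls t^{-5/4}$, we obtain
\[
|\cG'|\ls t^{-3}\mu^{1/2}e+\big(t^{-5/4}+\|\partial_tr\|_{10/3}\big)(e^2+\mu^3).
\]
By \eqref{rb}, the coefficient of $e^2+\mu^3$ is bounded and integrable. We insert \eqref{eG}, integrate from infinity and absorb $\cG^*$. This gives
\begin{equation}\label{Gstar}
\cG^*(t)\ls\Big(\int_t^\infty s^{-3}\mu^{1/2}ds\Big)^2+\int_t^\infty\big(s^{-6}\mu+|a|^2+\mu^3\big)ds .
\end{equation}

\emph{Step 3. Virial.} Let
\[
D=|b|^2+|a|^2+t^{-3}\mu^{3/2}>0,\qquad I(t)=\int_t^\infty D,
\]
where $b=(b_k)_{k\in\cS}$. We differentiate $\sum_kP_k-C_1A$ using \eqref{vir0}, \eqref{Aeq}, \eqref{HOm} and \eqref{sign}, and we bound $e$ by \eqref{eG}. The error $(\rho+\eps)|a|^2\le2|a|^2$ is absorbed by taking $C_1$ large, independently of $\rho$. The other errors involving only $a$ and $\mu$ are $o(D)$, except for $\rho t^{-6}\mu$, which comes from \eqref{HOm}. Integrating, we find for every $\rho\in(0,1]$
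\begin{equation}\label{key}
I(t)\ls\big(\mu|b|+(\rho+\mu)(\cG^*+D)\big)(t)+\int_t^\infty\Big[\Big(\rho+\frac\mu\rho+\sqrt{\cG^*}\Big)\cG^*+\rho s^{-6}\mu\Big]ds .
\end{equation}
By \eqref{Aeq}, \eqref{sign} and \eqref{apriori}, $\int_t^\infty|a|^2\ls t^{-11/2}$. Then \eqref{Gstar} gives $\cG^*\ls t^{-11/2}$. Taking $\rho=1/t$ in \eqref{key}, we get $I\ls t^{-91/18}=o(t^{-5})$.

\emph{Step 4. Extinction.} Put $\bar I=t^5I$, $\bar D=t^6D$ and $\Theta(t)=\sup_{s\ge t}\bar I(s)$. Then $\Theta>0$ and $\Theta\to0$. Fix $t$ large and write $\Theta=\Theta(t)$. For $s\ge t$, H\"older's inequality gives
\[
\int_s^\infty\tau^{-3}\mu^{1/2}d\tau\ls s^{-3}\Theta^{1/3},\qquad\int_s^\infty\tau^{-5}\mu\,d\tau\ls s^{-6}\Theta^{2/3}.
\]
By \eqref{Gstar}, it follows that
\[
\cG^*(s)\ls s^{-6}\Theta^{2/3}+s^{-5}\Theta\le o(1)\,s^{-5}\Theta^{2/3},
\]
where $o(1)$ refers to $t\to\infty$. Choose $\rho=\Theta^{1/3}/t$ in \eqref{key}. The integral is then $o(t^{-5}\Theta)$. Since $\mu\le t^{-2}\bar D^{2/3}$ and $|b|\le t^{-3}\bar D^{1/2}$, we obtain at time $t$
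\[
\bar I\ls o(\Theta)+\bar D^{7/6}+(\bar D\Theta)^{2/3}+\bar D\Theta^{1/3}+\bar D^{5/3}.
\]
Consequently, at any large time where $\bar I=\Theta$, we have $\bar D\gs\Theta^{6/7}$, and so
\begin{equation}\label{ext}
t\bar I'=5\bar I-\bar D\le-c_0\bar I^{6/7}.
\end{equation}
If $\bar I(t)<\Theta(t)$ for some large $t$, the supremum is attained at some $s>t$. There $\bar I(s)=\Theta(s)$ and $\bar I'(s)=0$, contradicting \eqref{ext}. Hence \eqref{ext} holds for all large $t$. Thus $\bar I^{1/7}$ decreases at least like $-\frac{c_0}7\log t$, which is impossible since $\bar I>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}
We return to the decomposition of $u$. Since $\cS=\emptyset$, Proposition~\ref{pr:red} applies with $p=8$. Hence $\te\ls t^{-4}$, and \eqref{ode} holds with $\sigma=q=2$. In particular $|y_k-z_k|\ls t^{-4}$.

We follow the argument of \cite{HJ} for damped gradient systems; here the damping has the opposite sign. Let $s=\log t$, $x=t^2\zeta$, $\eta=2x-t^3\beta$ and $V(x)=3|x|^2-m^{-1}U(x,z)$. Then $x$ stays in a compact subset of $(0,\infty)^K$, where $V$ is analytic, $\eta$ is bounded, and
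\[
\partial_sx=\eta+O(e^{-2s}),\qquad\partial_s\eta=5\eta-\nabla V(x)+O(e^{-2s}).
\]
(Here $e^{-2s}$ denotes the exponential.) Let $\mathcal N=|\eta|+|\nabla V(x)|+e^{-2s}$. For $\delta$ small and $C_2$ large,
\[
\mathcal L=\tfrac12|\eta|^2+V(x)-\delta\,\eta\cdot\nabla V(x)-C_2e^{-4s}\qquad\text{satisfies}\qquad\partial_s\mathcal L\gs\mathcal N^2.
\]
So $\mathcal L$ increases to a limit $\mathcal L_\infty$. The function $\mathcal N$ is square integrable and Lipschitz, hence tends to $0$. The limit points of $x$ thus form a compact set of critical points of $V$ at the level $\mathcal L_\infty$. By (A3), $(\mathcal L_\infty-\mathcal L)^{1-\theta}\ls\mathcal N$ for large $s$ and some $\theta\in(0,\frac12]$. Therefore
\[
-\partial_s(\mathcal L_\infty-\mathcal L)^\theta\gs\mathcal N\gs|\partial_sx|.
\]
Hence $x$ converges to a critical point $c$ of $V$, that is, to a solution of \eqref{alg}. The parameters in \eqref{distant} differ from the modulated ones by $o(\lambda_k)$, so the three limits follow.

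Finally, \eqref{mom} gives $\tm\pi_k'=t^{-6}(\nabla_{y_k}U(c,z)+o(1))$ and $y_k'=\pi_k+O(t^{-6})$. Thus, for the modulated centers,
\[
t^4(y_k-z_k)\to\frac{\nabla_{y_k}U(c,z)}{20\,\tm}.
\]
One of these limits is nonzero, because $\sum_kz_k\cdot\nabla_{y_k}U(c,z)=-3U(c,z)<0$. The vectors $\Lambda_kW_k$ and $\lambda_k\partial_iW_k$ are asymptotically orthogonal in $\dot H^1$. Hence
\[
\dd(t)\ge c_0\max_k|y_k-z_k|/\lambda_k-\|\nabla g\|_2\gs t^{-2}.\tag*{\qedsymbol}
\]

\section{Construction of multi-bubble solutions}\label{s4}
We prove Theorems~\ref{th2} and~\ref{th3} together, by backward shooting and compactness as in \cite{CMM,JM}. We take $(\sigma,p,q)=(2,8,2)$ for Theorem~\ref{th2}, and $(1,\frac92,\frac12)$ with the symmetry restriction for Theorem~\ref{th3}. The set $\cB$ contains all the indices.

\subsection{Bootstrap}
Increasing $\gamma<q$ slightly, we may assume that $\mathbf M+\gamma$ has no purely imaginary eigenvalue. For equal signs, this also holds for $\gamma=q=2$, by Lemma~\ref{le:ode}. Write $t^\gamma X=X_++X_-$ according to the sign of the real parts of the eigenvalues. Choose Euclidean norms on the two subspaces for which
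\[
\pm X_\pm\cdot(\mathbf M+\gamma)X_\pm\ge c_0|X_\pm|^2.
\]
Let $\alpha^\pm=t^{p/2}(a_k^\pm)_k$.

Fix the constants in \eqref{rough} so that these inequalities hold with room to spare in the limiting regime $X=0$, $\te=0$. Then fix $\rho$ as in Proposition~\ref{pr:red}, then $C_*$ large, and finally $T_0$ large. The bootstrap assumptions are \eqref{rough} and
\begin{equation}\label{box}
|X_\pm|\le C_*,\qquad|\alpha^\pm|\le1 .
\end{equation}

Let $T>T_0$ and $\mathfrak B=\{(X^0,\alpha^0):|X^0|\le2C_*,\ |\alpha^0|\le2\}$, where $X^0$ lies in the subspace of $X_-$. Given a point of $\mathfrak B$, let $(\zeta^0,\beta^0,y^0,\pi^0)$ be the parameters corresponding to $X=T^{-\gamma}X^0$ at time $T$. With scales $\zeta^0$ and centers $y^0$, prescribe
\[
\vec u(T)=\sum_k\big(W_k,\ \beta_k^0\Phi_k-\pi_k^0\cdot\nabla W_k\big)+\tfrac12T^{-p/2}\sum_k\alpha_k^0\big(-\nu^{-1}\zeta_k^0Y_k,\ Y_k\big).
\]
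Imposing \eqref{ortho} changes the scales and the centers by $O(T^{-\sigma-p/2})$. We use the orthogonality of $Y$ to $\Lambda W$ and $\nabla W$, together with \eqref{overlap} and \eqref{mod}. They give
\[
|b_k-\beta_k^0|+|y_k'-\pi_k^0|\ls T^{-2\sigma-1},\qquad\te(T)\ls T^{-p/2}.
\]
By \eqref{close} and \eqref{mom}, it follows that
\begin{equation}\label{init}
(X_+,X_-)(T)=(0,X^0)+O(1),\qquad(\alpha^+,\alpha^-)(T)=(0,\alpha^0)+o(1).
\end{equation}
The constants here are independent of $C_*$.

Let $T_\star$ be the infimum of the times $t\in[T_0,T]$ such that the solution exists, is modulated, and satisfies \eqref{rough} and \eqref{box} on $[t,T]$. If \eqref{box} fails at $T$, put $T_\star=T$.

\subsection{Closing the bootstrap}
\begin{proposition}\label{pr:shoot}
For some point of $\mathfrak B$, we have $T_\star=T_0$.
\end{proposition}
\begin{proof}
By (A4), the solution cannot cease to exist while the bootstrap assumptions hold. On $[T_\star,T]$, Proposition~\ref{pr:red} applies, with constants independent of $C_*$. Its conclusions and $X=o(1)$ strictly improve \eqref{rough}. For $\sigma=1$, the bound on $\nabla U$ uses the formulas in the proof of Lemma~\ref{le:ode}.

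By Lemma~\ref{le:ode}, for $T_0$ large,
\[
\pm t\,(|X_\pm|^2)'\ge c_0|X_\pm|^2-C|X_\pm|,
\]
with $C$ independent of $C_*$. The error in \eqref{aeq} is $O(t^{-2\sigma-1})=o(t^{-p/2})$. Therefore
\begin{equation}\label{trans}
\pm(|X_\pm|^2)'>0\ \text{ if }|X_\pm|=C_*,\qquad\pm(|\alpha^\pm|^2)'>0\ \text{ if }|\alpha^\pm|=1 .
\end{equation}
By \eqref{init} and \eqref{trans}, the bounds on $X_+$ and $\alpha^+$ are never saturated as time decreases.

Suppose that $T_\star>T_0$ on all of $\mathfrak B$. Then $|X_-|\ge C_*$ or $|\alpha^-|\ge1$ at time $T_\star$. By \eqref{trans} the exit is transversal, so $T_\star$ depends continuously on the data. The map
\[
(X^0,\alpha^0)\mapsto(X_-,\alpha^-)(T_\star)
\]
is thus continuous and does not vanish on $\mathfrak B$. On $\partial\mathfrak B$, \eqref{init} shows that $T_\star=T$, and that the linear homotopy from this map to the identity does not vanish. This contradicts the invariance of the Brouwer degree.
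\end{proof}

\subsection{Proof of Theorems~\ref{th2} and~\ref{th3}}
Let $u_n$ be the solution given by Proposition~\ref{pr:shoot} for $T=n$. By \eqref{box} and Proposition~\ref{pr:red}, uniformly in $n$ and in $t\in[T_0,n]$,
\[
\Big\|\vec u_n(t)-\Big(\sum_k\iota_kW_{c_kt^{-\sigma},\,z_k+\xi_kt^{-\sigma}},0\Big)\Big\|_\cE\ls|X|+t^\sigma|\zeta-\bla|+e\ls t^{-\gamma}.
\]
Increase $T_0$ so that this bound is below the constant in (A4). Extract a subsequence along which $\vec u_n(T_0)$ converges weakly in $\cE$. By (A4), the solution $u$ with the limiting data is defined on $[T_0,\infty)$, and $\vec u_n(t)\rightharpoonup\vec u(t)$ for each $t\ge T_0$. The estimate passes to the limit by weak lower semicontinuity. \qed

\appendix
\section{Quoted results}
\noindent\textbf{(A1) Coercivity} \cite[Section 2.2]{JM}. If $\lambda$ is small and $g$ satisfies the orthogonality conditions in \eqref{ortho}, then
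\[
\int|\nabla g|^2-f'\Big(\sum_k|W_k|\Big)g^2\ge c_0\|\nabla g\|_2^2-C\sum_k\lambda_k^{-2}\la Y_k,g\ra^2 .
\]
Since $f'(\bW)\le f'(\sum_k|W_k|)$, this covers all signs.

\medskip
\noindent\textbf{(A2) Linear estimates.} Let
\[
\|(r,\dot r)\|_{S(I)}=\|(r,\dot r)\|_{L^\infty(I;\cE)}+\|(r,|\nabla|^{-1}\dot r)\|_{L^{7/3}(I;L^{14/3})}.
\]
Let $\vec r$ solve $\partial_tr=\dot r+G_1$, $\partial_t\dot r=\Delta r+G_2$ and vanish at $t=\infty$. Then, for all $L>0$ and $z\in\R^5$,
\[
\|\vec r\,\|_S\ls\|(\nabla G_1,G_2)\|_{L^1L^2},\qquad\|\vec r\,\|_S\ls L^{1/2}\big\|\la(x-z)/L\ra(\nabla G_1,G_2)\big\|_{L^2L^2}.
\]
The first bound is the Strichartz inequality \cite{GV}. For the second, free waves satisfy the local energy estimate $\|\la x\ra^{-1}\nabla_{t,x}\phi\|_{L^2L^2}\ls\|\vec\phi(0)\|_\cE$; see \cite{Mo,MS}. One composes its dual with the homogeneous Strichartz inequality, applies the Christ--Kiselev lemma \cite{CK} (note that $\frac73>2$), and rescales.

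\medskip
\noindent\textbf{(A3) \L ojasiewicz inequality} \cite{Lo}. Let $V$ be real analytic near a compact set on which it is constant, equal to $V_0$. Then $|V-V_0|^{1-\theta}\ls|\nabla V|$ near this set, for some $\theta\in(0,\frac12]$.

\medskip
\noindent\textbf{(A4) The flow near a compact set} \cite[Appendix A]{JM}. There is $\eta_0>0$ with the following properties, for every compact set $\mathfrak K\subset\cE$. A solution of \eqref{nlw} which stays within distance $\eta_0$ of $\mathfrak K$ does not blow up in finite time. If solutions $\vec u_n$ stay within distance $\eta_0$ of $\mathfrak K$ on $[T_1,T_2]$ and $\vec u_n(T_1)\rightharpoonup\vec u_0$, then the solution with data $\vec u_0$ at $T_1$ exists on $[T_1,T_2]$, and it is the weak limit of $\vec u_n(t)$ at each time.

\end{document}
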